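\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\EE{{\mathcal E}}
\def\DD{{\mathcal D}}
\def\WW{{\mathcal W}}
\def\rk{\operatorname{rk}}
\def\spn#1{\langle #1\rangle}

\begin{document}

\title{Splitting of vector bundles on projective space\\ with torus symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Hartshorne's splitting conjecture for vector bundles on $\PP^n$ which are equivariant under a torus whose dimension exceeds an absolute constant. More precisely, for every $\varepsilon>0$ there is a number $d(\varepsilon)$ such that every bundle of rank $\leq(1-\varepsilon)(n+1)$ and symmetry rank $\geq d(\varepsilon)$ is a sum of line bundles. The tangent bundle shows that this range is asymptotically optimal. We also prove that a three-dimensional torus forces splitting up to a rank which is linear in $n$.
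\end{abstract}

\section{Introduction}

The subject of this paper is algebraic vector bundles of small rank on complex projective space $\PP^n$ in the presence of a torus action. We say that a bundle $E$ \emph{splits} if it is a direct sum of line bundles. Its \emph{symmetry rank} is the largest dimension of an algebraic torus which acts on $\PP^n$ with finite kernel and whose action lifts to $E$.

Non-split bundles of small rank are hard to find. For $n\geq6$ all known examples have rank at least $n-1$. Hartshorne \cite{Ha} conjectured that bundles of rank two split for $n\geq7$, and that smooth subvarieties of codimension $<n/3$ are complete intersections. By \emph{Hartshorne's splitting conjecture} we mean the corresponding statement for bundles of arbitrary rank: every bundle of rank $<n/3$ on $\PP^n$ splits. Without further assumptions it is not known, for any $r\geq2$, whether bundles of rank $r$ split once $n$ is large.

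Kaneyama \cite{Ka} and Klyachko \cite{Kl} treated the maximal symmetry rank $n$ and proved that in this case all bundles of rank $<n$ split. Ilten and S\"u\ss\ \cite{IS} obtained splitting results for bundles of low rank which are equivariant under special subtori of the maximal torus.

Our aim is to work with an arbitrary torus whose dimension depends neither on $n$ nor on the rank. The main result is the following.

\begin{theorem}\label{main}
For every $0<\varepsilon<1$ there is a number $d(\varepsilon)$ with the following property. If $E$ is a vector bundle on $\PP^n$ of symmetry rank $\geq d(\varepsilon)$ and of rank $\leq(1-\varepsilon)(n+1)$, then $E$ splits. In particular, Hartshorne's splitting conjecture holds for bundles of symmetry rank $\geq d(2/3)$.
\end{theorem}

Our proof gives a large value of $d(\varepsilon)$. If one only asks for some linear bound, three dimensions are enough.

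\begin{theorem}\label{three}
Let $E$ be a non-split bundle of rank $r$ on $\PP^n$ which is equivariant under a torus $T$ of dimension $\geq3$ acting on $\PP^n$ with finite kernel.
\begin{enumerate}
\item We have $n\leq Cr$ for an absolute constant $C$.
\item If $T$ has only isolated fixed points then $n<18r$.
\item We have $n\leq(2r-3)(r-2)+1$.
\end{enumerate}
\end{theorem}

The last part settles the splitting conjecture for $r\leq4$ and symmetry rank $\geq3$. For a generic action the full conclusion of Kaneyama and Klyachko needs only four dimensions. We say that an action of a $d$-dimensional torus is in \emph{general position} if any $d+1$ of its $n+1$ weights on $\C^{n+1}$ are affinely independent.

\begin{theorem}\label{generic}
Let $E$ be a bundle of rank $r$ on $\PP^n$ which is equivariant under a $d$-dimensional torus acting in general position. If $d\geq4$ and $r<n$, or if $d=3$ and $r\leq(n+1)/2$, then $E$ splits.
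\end{theorem}

Symmetry assumptions which do not grow with the dimension are familiar from Riemannian geometry. Kennard, Wiemeler and Wilking \cite{KWW} proved Hopf's conjecture on the Euler characteristic of positively curved manifolds for symmetry rank five. They pass to fixed point sets of subgroups, chosen by studying the configuration of weights. Nienhaus \cite{Ni} brought real incidence geometry into that subject. We use both ideas. Our main combinatorial input is a theorem of Sylvester--Gallai type due to Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY}.

The classical examples (see \cite{OSS,Ho}) show how much room is left.

\bigskip\noindent
{\bf (i) The tangent bundle} has rank $n$ and symmetry rank $n$. So the factor $1-\varepsilon$ in Theorem \ref{main} cannot be replaced by $1$, and the bound $r<n$ in Theorem \ref{generic} is sharp.

\bigskip\noindent
{\bf (ii) Null correlation bundles} exist for odd $n\geq3$. They have rank $n-1$ and symmetry rank $(n+1)/2$. So the bound $r<n$ requires an assumption on the weights.

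\bigskip\noindent
{\bf (iii) Horrocks' bundle} of rank three on $\PP^5$ is equivariant under $SL_3$. Like the null correlation bundle on $\PP^3$, it shows that Part 3 of Theorem \ref{three} fails for two-dimensional tori. We do not know whether Part 1 holds for tori of dimension one or two.

\bigskip
Section \ref{tools} fixes the notation and lists the results we quote. In Section \ref{pieces} we decompose a bundle over coordinate subspaces and bound the ranks of the summands. Theorem \ref{main} is proved in Section \ref{large} and Theorem \ref{three} in Section \ref{small}. The two cases of Theorem \ref{generic} are obtained in Sections \ref{pieces} and \ref{small}.

\section{Tools from geometry and combinatorics}\label{tools}

Let a torus $T$ of dimension $d$ act on $\PP^n$ with finite kernel. We lift the action to a diagonal action on $V=\C^{n+1}$ and put $G=\C^*\times T$, where $\C^*$ acts by scalars. Let $\Lambda\cong\Q^{d+1}$ be the rational character space of $G$ and let $\ell_0,\ldots,\ell_n\in\Lambda$ be the weights of $V$.

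The weights span $\Lambda$ and lie in an affine hyperplane which misses the origin. Thus distinct weights are never proportional, and we may regard the weights as points of an affine space of dimension $d$. The number of indices $i$ with $\ell_i=\ell$ is the \emph{multiplicity} $\mu(\ell)$. For a set $I$ of indices let $V_I\subset V$ and $\PP_I\subset\PP^n$ be the coordinate subspaces, and let $\spn I\subset\Lambda$ be the span of the $\ell_i$, $i\in I$.

We identify a $T$-equivariant bundle on $\PP_I$, $|I|\geq2$, with its pull-back to $V_I\setminus0$, which is $G$-equivariant. The bundle splits if and only if its graded module of sections is free, that is, if and only if the pull-back is trivial. In this case the graded Nakayama lemma gives a basis of eigensections. So the bundle is a sum of line bundles $\OO(\chi)$, where $\OO(\chi)$ is the trivial line bundle on $V_I\setminus0$ twisted by a character $\chi$ of $G$. These characters are unique up to order. A direct summand of a split bundle splits.

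The identity component of the kernel of the $G$-action on $V_I$ acts on the fibres of an equivariant bundle $E$ over $V_I\setminus0$. This gives an equivariant decomposition
\[
E|_{\PP_I}=\bigoplus_{w\in\Lambda/\spn I}E_{I,w}.
\]
We call the non-zero summands the \emph{pieces} of $E$ over $I$. If $A\subset I$ and $w\in\Lambda/\spn A$, we also write $E_{I,w}$ for the piece indexed by the image of $w$. Its restriction to $\PP_A$ is the sum of the $E_{A,w'}$ with $w'\equiv w$ modulo $\spn I$.

\bigskip\noindent
{\bf Horrocks' theorem (\cite[Ch.~I, \S2.3]{OSS}):} A bundle $F$ on $\PP^m$, $m\geq2$, splits if and only if $H^i(\PP^m,F(k))=0$ for all $k$ and all $0<i<m$. It splits if and only if its restriction to some plane splits.

\bigskip
Let $\delta>0$. A list of vectors $v_1,\ldots,v_m$, possibly with repetitions, is called \emph{$\delta$-correctable} if for every $i$ and every set $\Delta$ of at most $\delta m$ indices there are $j,k\notin\Delta$ such that $v_i$ lies in the span of $v_j$ and $v_k$. Such a list is also known as a linear $2$-query locally correctable code.

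\bigskip\noindent
{\bf Dimension theorem (\cite{BDWY}, see also \cite{DSW}):} There is an integer $D(\delta)$, bounded by a polynomial in $1/\delta$, such that every $\delta$-correctable list in a complex vector space spans a subspace of dimension $\leq D(\delta)$.

\bigskip
The next two results are only used in Section \ref{small}. They are usually stated in the real plane and extend to real affine and projective spaces by a generic projection.

\bigskip\noindent
{\bf Weak Dirac theorem (\cite{Han}):} A set of $m$ points which is not collinear contains a point which is joined to the others by at least $m/3$ distinct lines.

\bigskip\noindent
{\bf Szemer\'edi--Trotter theorem (\cite{ST}):} The number of incidences between $s$ points and $t$ lines is $O(s^{2/3}t^{2/3}+s+t)$. For $k\geq2$ the number of lines which contain at least $k$ of $s$ given points is $O(s^2/k^3+s/k)$.

\bigskip
We also need a lemma on subbundles of split bundles. Statements of this kind go back to Tango \cite{Ta} and Faltings \cite{Fa}. We include a proof.

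\begin{lemma}\label{sub}
Let $\C^*$ act on $U=\C^a$ through a non-trivial scalar character. Let $S$ be an equivariant bundle of rank $u<a$ on $U\setminus0$ which is trivial as a vector bundle. If $F\subset S$ is an invariant subbundle, then $F$ and $S/F$ are trivial.
\end{lemma}

\begin{proof}
We use induction on $u$ and may assume $0<\rk F<u$, so that $a\geq3$. Choose a basis $s_1,\ldots,s_u$ of eigensections of $S$ and let $S'$ be the span of $s_2,\ldots,s_u$. The sets
\[
Z_1=\{x\mid F_x\subset S'_x\},\qquad Z_2=\{x\mid s_1(x)\in F_x\}
\]
are disjoint closed cones in $U\setminus0$. They are the zero sets of sections of $F^*$ and of $S/F$. If both were non-empty, their images in $\PP^{a-1}$ would have codimensions adding up to at most $u\leq a-1$, and would meet. So one of them is empty.

If $Z_1$ is empty, then $F\cap S'$ is a subbundle of $S'$ with quotient $S/F$, and both are trivial by induction. Moreover $F$ is an extension of $\OO$ by $F\cap S'$. It is trivial since $H^1(U\setminus0,\OO)=0$. If $Z_2$ is empty we apply the same argument to $(S/F)^*\subset S^*$.
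\end{proof}

\section{Ranks of pieces}\label{pieces}

Let $A$ be a set of at least two indices and let $\ell\notin\spn A$ be a weight. Put $U=V_A$ and let $W\neq0$ be a coordinate subspace on which $G$ acts by $\ell$. There is a one-parameter subgroup $\rho$ of $G$ which acts trivially on $U$ and by $t\mapsto t^e$, $e>0$, on $W$. Then $\rho'(t)=t^e\rho(t)^{-1}$ acts trivially on $W$ and by a non-trivial scalar character on $U$.

Let $\EE$ be an equivariant bundle on $(U\oplus W)\setminus0$ and let $\EE|_{U\setminus0}=\bigoplus_kF_k$ be its decomposition under $\rho$. Put $\Omega=(U\setminus0)\times W$ and let $\pi:\Omega\to U\setminus0$ be the projection.

\begin{lemma}\label{filtration}
\begin{enumerate}
\item The bundle $\EE|_\Omega$ has a $G$-invariant filtration by subbundles with quotients $\pi^*F_k$. The filtration splits over $(U\setminus0)\times0$.
\item For $z\in W\setminus0$ the bundle $\EE|_{U\times\{z\}}$ is trivial.
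\end{enumerate}
\end{lemma}

\begin{proof}
Grade the sections of $\EE$ by $\rho$, with the sign chosen so that the coordinates of $W$ have positive degree. Let $F_k$ have degree $k$. Over a small affine open set $U_0\subset U\setminus0$ choose bases of the $F_k$ and lift them to homogeneous sections over $U_0\times W$. The set where the lifts fail to be a basis is closed, is $\rho$-invariant and misses $U_0\times0$. Hence it is empty.

The sections of degree $\leq k$ generate the subbundle spanned by the basis elements of degree $\leq k$. These subbundles do not depend on the choices and form the required filtration. Part 2 follows by the same lifting argument, applied to $\rho'$ and a basis of eigenvectors in the fibre at $(0,z)$.
\end{proof}

\begin{proposition}\label{flat}
Let $F$ be a non-split equivariant bundle on $\PP_I$. If $A\subset I$ and $\spn A\neq\spn I$, then $\rk F\geq|A|$.
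\end{proposition}

\begin{proof}
Suppose $\rk F<|A|$. Since $\rk F\geq2$ we have $|A|\geq3$. Choose $i\in I$ with $\ell_i\notin\spn A$, let $W$ be the $i$-th coordinate axis and let $\EE$ be the restriction of $F$. By Lemma \ref{filtration}, $\EE$ is trivial over $(U\setminus0)\times\{z\}$ and has a $\rho'$-invariant filtration there with quotients $F_k$. Repeated use of Lemma \ref{sub} shows that all $F_k$ are trivial. So $F$ splits on $\PP_A$, and hence on $\PP_I$ by Horrocks' theorem. This is a contradiction.
\end{proof}

Now let $E$ be an equivariant bundle of rank $r$ on $\PP^n$ and let $E_{A,w}$ be a piece. Its \emph{partners in direction $\ell$} are the pieces $E_{A,w+c\ell}$ with $c\in\Q\setminus0$. Let $h(w,\ell)$ be the sum of their ranks. Directions which are not proportional modulo $\spn A$ give disjoint sets of partners.

Let $I$ be the union of $A$ and all indices of weight $\ell$. We apply the discussion above to
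\[
\EE=E_{I,w},\qquad \dim W=\mu(\ell).
\]
The bundles $F_k$ are then exactly $E_{A,w}$ and its partners in direction $\ell$.

\begin{proposition}\label{partners}
\begin{enumerate}
\item If $h(w,\ell)=0$ then $E_{I,w}$ splits.
\item If $E_{A,w}$ does not split then $\rk E_{A,w}+h(w,\ell)\geq\mu(\ell)$.
\item Suppose $|A|=4$. If $E_{A,w}$ does not split and all its partners in direction $\ell$ split, then $h(w,\ell)\geq\mu(\ell)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $F=E_{A,w}$.

Ad 1: By Lemma \ref{filtration} we have $\EE|_\Omega\cong\pi^*F$, and restriction to $(U\setminus0)\times\{z\}$ shows that $F$ is trivial. So $\EE$ is trivial outside a subset of codimension $\geq2$, and therefore trivial.

Ad 2: The left hand side is the rank of the non-split bundle $\EE$. Apply Proposition \ref{flat} to the set of indices of weight $\ell$.

Ad 3: Here $\PP_A=\PP^3$. By Horrocks' theorem and Serre duality we may assume, after replacing $\EE$ by its dual if necessary, that
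\[
H:=H^1(U\setminus0,F)=\bigoplus_kH^1(\PP^3,F(k))\neq0.
\]
This is a finite-dimensional graded $\C[U]$-module. Hence $\bar H=H/\mathfrak mH$ is non-zero, where $\mathfrak m\subset\C[U]$ is the ideal of the origin.

Let $R=\C[U\oplus W]$. Since $\dim U=4$ we have $H^0(\Omega,\OO)=R$ and $H^1(\Omega,\OO)=H^2(\Omega,\OO)=0$. Lemma \ref{filtration} gives subbundles $\EE'\subset\EE''\subset\EE|_\Omega$ with $\EE''/\EE'\cong\pi^*F$. The bundles $\EE'$ and $\EE/\EE''$ are iterated extensions of trivial bundles on $\Omega$ and thus trivial. It follows that $H^1(\Omega,\EE'')\cong H\otimes\C[W]$. We obtain an exact sequence of $R$-modules
\[
R^{\,b}\overset{\partial}{\longrightarrow}H\otimes\C[W]\longrightarrow H^1(\Omega,\EE),
\qquad b=\rk(\EE/\EE'')\leq h(w,\ell).
\]

The module $H^1(\Omega,\EE)$ is supported at the origin. Indeed, any other point has an affine neighbourhood on which $\EE$ is trivial, and removing a subset of codimension four from a smooth affine variety does not create first cohomology. Therefore the reduction of $\partial$ modulo $\mathfrak m$,
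\[
\bar\partial:\C[W]^b\longrightarrow\bar H\otimes\C[W],
\]
is surjective at every $z\in W\setminus0$.

On the other hand $\bar\partial$ vanishes at $z=0$. This is because the connecting homomorphism commutes with restriction to $(U\setminus0)\times0$, where the filtration splits. Composing $\bar\partial$ with a non-zero linear form on $\bar H$ gives $b$ polynomials on $W$ whose common zero set is $\{0\}$. Hence $b\geq\dim W=\mu(\ell)$.
\end{proof}

\begin{corollary}\label{count}
Suppose $E$ does not split. Let $\DD$ be a set of weights which are non-zero and pairwise non-proportional modulo $\spn A$.
\begin{enumerate}
\item If $|A|\geq3$ then $r\geq2+|\DD|$.
\item If $|A|=4$ then $2r\geq\sum_{\ell\in\DD}\mu(\ell)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Horrocks' theorem some piece over $A$ does not split. Let $E_{A,w}$ be such a piece of minimal rank $g\geq2$. Then $r\geq g+\sum_{\ell\in\DD}h(w,\ell)$. Part 1 of Proposition \ref{partners} gives $h(w,\ell)\geq1$, which proves the first claim.

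Let $|A|=4$. If all partners in direction $\ell$ split, then $h(w,\ell)\geq\mu(\ell)$ by Part 3. Otherwise $h(w,\ell)\geq g$, and Part 2 gives $2h(w,\ell)\geq\mu(\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic} for $d\geq4$]
Let $A$ consist of three indices. The other $n-2$ weights are non-zero and pairwise non-proportional modulo $\spn A$. If $E$ does not split, Corollary \ref{count} gives $r\geq n$.
\end{proof}

\section{Large symmetry rank}\label{large}

This section contains the proof of Theorem \ref{main}. Put $N=n+1$. The first step is to find a coordinate $\PP^3$ modulo which most weights stay apart.

\begin{lemma}\label{apart}
Let $0<\eta<1$ and $d+1>D(\eta/4)+3$. There are a set $A$ of four indices and a set $\Delta$ of at most $\eta N$ indices such that the distinct weights among the $\ell_j$, $j\notin\Delta$, are non-zero and pairwise non-proportional modulo $\spn A$.
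\end{lemma}

\begin{proof}
By the dimension theorem the list $\ell_0,\ldots,\ell_n$ is not $\eta/4$-correctable. So there are an index $i_1$ and a set $\Delta_1$ of at most $\eta N/4$ indices such that $\ell_{i_1}$ is not in the span of $\ell_j$ and $\ell_k$ for any $j,k\notin\Delta_1$. In other words, each of these spans injects into $\Lambda/\Q\ell_{i_1}$.

Apply the same argument to the image of the whole list in this quotient, and then twice more. The assumption on $d$ allows all four steps. Each chosen vector is non-zero in the quotient in which it is chosen, so the indices $i_1,\ldots,i_4$ are distinct. Put $A=\{i_1,\ldots,i_4\}$ and $\Delta=\Delta_1\cup\ldots\cup\Delta_4$. For $j,k\notin\Delta$ the span of $\ell_j$ and $\ell_k$ injects into $\Lambda/\spn A$.
\end{proof}

Together with Corollary \ref{count} the lemma shows that a non-split bundle has rank at least $(1-\eta)N/2$. For $\eta=1/3$ this already proves the splitting conjecture for symmetry rank $d\geq D(1/12)+3$. To remove the factor $1/2$ we have to show that non-split partners are rare.

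\begin{proof}[Proof of Theorem \ref{main}]
We fix the constants
\[
\eta=\varepsilon/5,\quad q=\lceil1/\eta\rceil,\quad\theta=\eta^q,\quad
\gamma=\theta^2/6,\quad k=D(\theta^2/24)+5,
\]
and assume that $d+1$ is larger than both $k/\gamma$ and $D(\eta/4)+3$. Suppose that $E$ does not split and has rank $r\leq(1-5\eta)N$.

For a subspace $L\subset\Lambda$ let $m(L)$ be the number of indices $i$ with $\ell_i\in L$. Start with $L=0$. As long as it is possible, enlarge $L$ by at most $k$ dimensions in such a way that $m(L)$ grows by at least $\gamma N$. After at most $1/\gamma$ steps we arrive at a subspace $L\neq\Lambda$ such that
\begin{equation}\label{maximal}
m(L')<m(L)+\gamma N\quad\text{whenever }L\subset L'\text{ and }\dim L'\leq\dim L+k.
\end{equation}

Choose $A$ and $\Delta$ as in Lemma \ref{apart}, and choose a weight $\ell_*\notin L$. Put $L_1=L+\spn A+\Q\ell_*$. Let $\DD$ be the set of distinct weights $\ell_j\notin L_1$ with $j\notin\Delta$. Since $\gamma\leq\eta$, property (\ref{maximal}) gives
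\begin{equation}\label{mass}
\sum_{\ell\in\DD}\mu(\ell)\geq N-m(L)-2\eta N.
\end{equation}

\medskip\noindent
{\em Claim 1}: Every non-split piece $E_{A,w}$ satisfies
\[
\sum_{\ell\in\DD}\bigl(\mu(\ell)-h(w,\ell)\bigr)\geq3\eta N.
\]

Let $J$ be the set of indices with weight in $L_1$. The bundle $E_{J,w}$ does not split. The weights in $L$ do not span $\spn J$, because $\ell_*\in\spn J$. So $\rk E_{J,w}\geq m(L)$ by Proposition \ref{flat}. No partner of $E_{A,w}$ in a direction $\ell\in\DD$ is a summand of the restriction of $E_{J,w}$, since $\ell\notin\spn J$. Hence
\[
r\geq m(L)+\sum_{\ell\in\DD}h(w,\ell),
\]
and the claim follows from (\ref{mass}).

\medskip
By Horrocks' theorem there are non-split pieces over $A$. Let $g$ be their smallest rank and put $M=N/g$. The $q$ intervals $(g\eta^{-i},g\eta^{-i-1}]$, $0\leq i<q$, are disjoint. So we can choose $t=g\eta^{-i}$ such that the multiplicities which lie in $(t,t/\eta]$ add up to at most $\eta N$. Let
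\[
\WW=\{w\mid E_{A,w}\text{ does not split and has rank}\leq t\},\qquad
\DD'=\{\ell\in\DD\mid\mu(\ell)>g\}.
\]
The set $\WW$ is non-empty. Both sets have at most $M$ elements.

\medskip\noindent
{\em Claim 2}: For every $w\in\WW$ there are at least $\theta M$ weights $\ell\in\DD'$ such that the line $w+\Q\ell$ in $\Lambda/\spn A$ contains a second point of $\WW$.

\medskip
Consider the sum in Claim 1. By Part 2 of Proposition \ref{partners} each term is at most $t$. So the terms with $\mu(\ell)>t/\eta$ are smaller than $\eta\mu(\ell)$ and contribute at most $\eta N$. The terms with $t<\mu(\ell)\leq t/\eta$ contribute at most $\eta N$ by the choice of $t$. Consequently there are at least $\eta N/t\geq\theta M$ weights $\ell\in\DD$ with
\[
h(w,\ell)<\mu(\ell)\leq t.
\]
For each of them Part 3 of Proposition \ref{partners} provides a non-split partner in direction $\ell$. Its rank lies between $g$ and $h(w,\ell)$. Thus its index belongs to $\WW$, and $\mu(\ell)>g$. This proves the claim.

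\medskip
Different directions give different second points, so $|\WW|\geq\theta M$. In $\Q\oplus\Lambda/\spn A$ consider the vectors $(1,w)$, $w\in\WW$, and $(0,\ell)$, $\ell\in\DD'$. They are pairwise non-proportional, and there are at most $2M$ of them.

For each $\ell\in\DD'$ group the points of $\WW$ according to the lines parallel to $\ell$. In a group of $p\geq2$ points choose $\lfloor p/2\rfloor\geq p/3$ disjoint pairs. Each pair $\{w,w'\}$ gives a triple $(1,w),(1,w'),(0,\ell)$ in which every vector lies in the span of the other two. Two such triples have at most one vector in common. By Claim 2 there are at least $\theta^2M^2/3$ triples.

Whenever a vector lies in fewer than $\theta^2M/6$ of the triples, delete it together with these triples, and repeat. In total fewer than $\theta^2M^2/3$ triples are deleted. We are left with a non-empty set $X$ of vectors, each of which lies in at least $\theta^2M/6$ triples contained in $X$.

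A subset of $X$ with at most $(\theta^2/24)|X|\leq\theta^2M/12$ elements cannot meet all the disjoint pairs which complete a given vector to a triple. So $X$ is $\theta^2/24$-correctable. By the dimension theorem it spans a space of dimension $\leq k-5$.

The set $X$ contains a vector $(1,w)$, and therefore at least $\theta^2M/6$ vectors $(0,\ell)$. These weights $\ell$ lie outside $L$ and span a subspace of $\Lambda$ of dimension $\leq k-1$. Their multiplicities add up to at least $g\theta^2M/6=\gamma N$. This contradicts (\ref{maximal}).
\end{proof}

\section{Symmetry rank three}\label{small}

For $d=3$ there is only one direction modulo the span of three independent weights. We therefore replace $\PP_A$ by a line. All pieces over a line split, and the role of the non-split piece is taken over by the equivariant Chern classes.

\begin{proposition}\label{line}
Let $E$ be a non-split equivariant bundle of rank $r$ on $\PP^n$. Let $A=\{0,1\}$ with $\ell_0\neq\ell_1$. If $\DD$ is a set of weights which are non-zero and pairwise non-proportional modulo $\spn A$, then $|\DD|\leq2r-3$.
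\end{proposition}

\begin{proof}
We may assume that $\DD$ is non-empty. Recall that
\[
H_T^*(\PP_I;\Q)=\operatorname{Sym}(\Lambda)\big/\textstyle\prod_{i\in I}\ell_i,
\]
compatibly with restriction. Choose homogeneous representatives $c_i$ of the equivariant Chern classes of $E$ and put $P=\sum_ic_i\lambda^{r-i}$. On the line $\PP_A$ we have $E=\bigoplus_k\OO(\chi_k)$. With $Q=\prod_k(\lambda+\chi_k)$ it follows that
\[
P=Q+\ell_0\ell_1R
\]
for a polynomial $R\in\operatorname{Sym}(\Lambda)[\lambda]$ which is homogeneous of degree $r-2$. We denote reduction modulo $(\ell_0,\ell_1)$ by a bar.

\medskip\noindent
{\em Claim}: $\bar R\neq0$.

\medskip
Otherwise the constant coefficient of $\lambda^{r-2}$ in $R$ vanishes. Then the ordinary second Chern class is $c_2(E)=\sum_{i<k}a_ia_k$, where $a_k$ is the degree of $\OO(\chi_k)$. This equality is known to force splitting (cf.\ \cite{EF}). In our situation there is a direct argument.

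Add to $A$ one index with weight in $\DD$, and let $p$ be the corresponding vertex of the resulting plane. By Lemma \ref{filtration}, on the complement of $p$ in this plane $E$ has a filtration whose quotients are sums of the $\OO(a_k)$. Extend it to a filtration by saturated subsheaves on the plane. The quotients are torsion-free, and their double duals are the same sums of line bundles. Hence $c_2(E)-\sum_{i<k}a_ia_k$ is the total colength of the quotients in their double duals. If it vanishes, then $E$ is an iterated extension of line bundles on the plane and splits there. This contradicts Horrocks' theorem and proves the claim.

\medskip
Since $\bar R\neq0$ has smaller degree than $\bar Q$, there is a value $\bar\chi$ which occurs exactly $g$ times among the $\bar\chi_k$ and for which $(\lambda+\bar\chi)^g$ does not divide $\bar R$. Write
\[
\bar R=(\lambda+\bar\chi)^eR',\qquad e<g,\qquad f:=R'(-\bar\chi)\neq0.
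\]
Here $f\in\operatorname{Sym}(\Lambda/\spn A)$ has degree at most $r-2$. The piece $E_{A,\bar\chi}$ has partners in at most $r-1$ of the directions in $\DD$. It suffices to show that $\bar\ell$ divides $f$ for every other $\ell\in\DD$, since there can then be at most $r-2$ such weights.

Let $I$ be the union of $A$ and one index of such a weight $\ell$. For each piece $E_{I,w}$ write its Chern polynomial as $P_w=Q_w+\ell_0\ell_1R_w$, where $Q_w$ is the product of the $\lambda+\chi_k$ with $\chi_k\equiv w$ modulo $\spn I$. We have $P\equiv\prod_wP_w$ modulo $\ell_0\ell_1\ell$. Subtracting $Q$ and dividing by $\ell_0\ell_1$ gives
\[
R\equiv\sum_wR_w\prod_{w'\neq w}Q_{w'}\pmod{\ell_0,\ell_1,\ell}.
\]
Let $w_0$ be the image of $\bar\chi$. By Part 1 of Proposition \ref{partners} the piece $E_{I,w_0}$ splits. Its characters are determined by its restriction to the line, so we may take $R_{w_0}=0$. All remaining terms contain the factor $Q_{w_0}$, which reduces to $(\lambda+\bar\chi)^g$. Since $e<g$, we conclude that $\lambda+\bar\chi$ divides $R'$ modulo $\bar\ell$. Thus $\bar\ell$ divides $f$.
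\end{proof}

\begin{proof}[Proof of Theorem \ref{generic} for $d=3$]
The weights $\ell_2,\ldots,\ell_n$ are non-zero and pairwise non-proportional modulo $\ell_0$ and $\ell_1$. If $E$ does not split, then $n-1\leq2r-3$, that is, $r\geq(n+2)/2$.
\end{proof}

To deal with weights of large multiplicity we need a variant of Beck's theorem \cite{Be}, which is proved by his dyadic counting argument. For a point $p$ and a finite set $S'$ let $\nu(p,S')$ be the number of lines joining $p$ to the points of $S'\setminus\{p\}$.

\begin{lemma}\label{beck}
There is an absolute constant $K$ with the following property. For every finite set $S\subset\R^d$ which is not collinear there is a line $L_0$ such that every subset $S'\subset S$ satisfies
\[
|S'|\leq K\Bigl(|S'\cap L_0|+\frac1{|S|}\sum_{p\in S}\nu(p,S')\Bigr).
\]
\end{lemma}

\begin{proof}
Put $s=|S|\geq3$ and $s'=|S'|$, and assume $s'>0$. Let $L_0$ be a line containing the largest number of points of $S$. Any other line contains at most $(s+1)/2\leq2s/3$ of them. We take $K=3K_0$ for a large constant $K_0$.

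Suppose some line $L$ contains more than $s'/K_0$ points of $S'$. If $L=L_0$ we are done. Otherwise at least $s/3$ points $p\in S$ lie off $L$. Each of them has $\nu(p,S')>s'/K_0$, and we are done again.

Suppose there is no such line. For $K_0\leq k\leq s'/K_0$ let $t$ be the number of lines containing at least $k$ and fewer than $2k$ points of $S'$. By the Szemer\'edi--Trotter theorem $t=O(s'^2/k^3+s'/k)$. The number of pairs $(p,p')\in S\times S'$ of distinct points which span one of these lines is therefore
\[
O\bigl(k(s^{2/3}t^{2/3}+s+t)\bigr)=O\bigl(ss'(1/k+(k/s')^{1/3})\bigr),
\]
where we used $k\leq s'\leq s$. Summing over $k=2^iK_0$ gives $O(ss'K_0^{-1/3})$, which is at most $ss'/3$ for large $K_0$.

There are $(s-1)s'\geq2ss'/3$ pairs of distinct points in total. So at least $ss'/3$ of them span a line with fewer than $K_0$ points of $S'$. This gives $\sum_{p\in S}\nu(p,S')\geq ss'/(3K_0)$.
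\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
We regard the weights as points which span an affine space of dimension $d\geq3$. By Proposition \ref{flat} every line and every plane contains at most $r$ weights, counted with multiplicity. By Proposition \ref{line} the line through two distinct weights spans at most $2r-3$ planes with the other weights.

Ad 3: Fix a line through two distinct weights, and suppose that it contains $a\geq2$ weights counted with multiplicity. Then
\[
n+1\leq a+(2r-3)(r-a)\leq2+(2r-3)(r-2).
\]

Ad 2: Let $m$ be the number of distinct weights. By the weak Dirac theorem one of them is joined to the others by at least $m/3$ lines. These lines form a spanning set of points in a projective space of dimension $d-1\geq2$. A second application of the theorem shows that one of the lines spans at least $m/9$ planes with the other weights. Hence
\begin{equation}\label{distinct}
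m\leq9(2r-3)<18r.
\end{equation}
If the fixed points are isolated, then $m=n+1$.

Ad 1: By (\ref{distinct}) the weights of multiplicity $\leq3$ account for fewer than $54r$ indices. Let $S$ be the set of weights of multiplicity $\geq4$. If $S$ is collinear it accounts for at most $r$ indices.

Otherwise put $S_j=\{\ell\in S\mid\mu(\ell)\geq j\}$ for $j\geq1$. Given $p\in S$, let $A$ consist of four indices of weight $p$. On every line joining $p$ to another point of $S$ choose a point of $S\setminus\{p\}$ of largest multiplicity, and let $\DD$ be the set of chosen points. Part 2 of Corollary \ref{count} gives
\[
\sum_{j\geq1}\nu(p,S_j)=\sum_{\ell\in\DD}\mu(\ell)\leq2r.
\]
We now apply Lemma \ref{beck} to each $S_j$ and add up. Since $\sum_j|S_j\cap L_0|\leq r$, we obtain
\[
\sum_{\ell\in S}\mu(\ell)=\sum_{j\geq1}|S_j|\leq3Kr.
\]
In both cases $n+1\leq(54+3K)r$.
\end{proof}

\begin{thebibliography}{99}

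\bibitem{BDWY} B. Barak, Z. Dvir, A. Wigderson and A. Yehudayoff, \emph{Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes}, Proc. 43rd ACM Symposium on Theory of Computing (2011), 519--528.

\bibitem{Be} J. Beck, \emph{On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H os in combinatorial geometry}, Combinatorica 3 (1983), 281--297.

\bibitem{DSW} Z. Dvir, S. Saraf and A. Wigderson, \emph{Improved rank bounds for design matrices and a new proof of Kelly's theorem}, Forum Math. Sigma 2 (2014), e4.

\bibitem{EF} G. Elencwajg and O. Forster, \emph{Bounding cohomology groups of vector bundles on $\PP_n$}, Math. Ann. 246 (1980), 251--270.

\bibitem{Fa} G. Faltings, \emph{Ein Kriterium f\"ur vollst\"andige Durchschnitte}, Invent. Math. 62 (1981), 393--401.

\bibitem{Han} Z. Han, \emph{A note on the weak Dirac conjecture}, Electron. J. Combin. 24 (2017), Paper 1.63.

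\bibitem{Ha} R. Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. 80 (1974), 1017--1032.

\bibitem{Ho} G. Horrocks, \emph{Examples of rank three vector bundles on five-dimensional projective space}, J. London Math. Soc. 18 (1978), 15--27.

\bibitem{IS} N. Ilten and H. S\"u\ss, \emph{Equivariant vector bundles on $T$-varieties}, Transform. Groups 20 (2015), 1043--1073.

\bibitem{Ka} T. Kaneyama, \emph{Torus-equivariant vector bundles on projective spaces}, Nagoya Math. J. 111 (1988), 25--40.

\bibitem{KWW} L. Kennard, M. Wiemeler and B. Wilking, \emph{Splitting of torus representations and applications in the Grove symmetry program}, arXiv:2106.14723.

\bibitem{Kl} A. A. Klyachko, \emph{Equivariant bundles on toral varieties}, Math. USSR-Izv. 35 (1990), 337--375.

\bibitem{Ni} J. Nienhaus, \emph{An improved four-periodicity theorem and a conjecture of Hopf with symmetry}, arXiv:2211.13151.

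\bibitem{OSS} C. Okonek, M. Schneider and H. Spindler, \emph{Vector bundles on complex projective spaces}, Progress in Mathematics 3, Birkh\"auser, 1980.

\bibitem{ST} E. Szemer\'edi and W. T. Trotter, \emph{Extremal problems in discrete geometry}, Combinatorica 3 (1983), 381--392.

\bibitem{Ta} H. Tango, \emph{On $(n-1)$-dimensional projective spaces contained in the Grassmann variety $Gr(n,1)$}, J. Math. Kyoto Univ. 14 (1974), 415--460.

\end{thebibliography}

\end{document}
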